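\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\rd}{{\rm d}}
\newcommand{\rdV}{{\rm dV}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{Minimizers of the conformal energy in every homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of minimizing the conformally invariant energy $\int_M\abs{\rd u}^n$ in a homotopy class of maps from a closed oriented $n$-manifold. If $n\ge5$ and $M$ is not locally conformally flat, we prove that every class of maps into a compact simply connected homogeneous space of dimension less than $n$ contains a minimizer. The reason is that any bubble, once suitably positioned, lowers its energy to first order in the Weyl tensor. For $n=3$ we rotate the bubble against the differential of the map that carries it, and we obtain a minimizing $3$-harmonic map $\Sp^3\to\Sp^2$ of every Hopf invariant. This completes a theorem of Rivi\`ere from 1998, which provides such maps for an unspecified infinite set of Hopf invariants.
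\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$, $n\ge3$, be closed, connected and oriented, and let $N$ be a closed simply connected Riemannian manifold. For $u\in W^{1,n}(M,N)$ set
\[
E(u)\coloneqq\int_M\abs{\rd u}^n\,\rdV_g .
\]
This energy depends only on the conformal class of $g$, and its critical points are the $n$-harmonic maps. Each $u\in W^{1,n}(M,N)$ has a homotopy class $[u]\in[M,N]$. Define
\begin{equation}\label{eq:inf}
e_M(\alpha)\coloneqq\inf_{[u]=\alpha}E(u),\qquad\alpha\in[M,N],
\end{equation}
and call $u$ a \emph{minimizer} if $E(u)=e_M([u])$. Minimizers are of class $C^{1,\tau}$, see Appendix~\ref{app}. A minimizing sequence may leave its class in the limit by splitting off spheres, so the direct method does not answer the following question.

\medskip
\noindent{\bf Existence problem.} {\it For which $M$ and $N$ does every homotopy class contain a minimizer? In particular, is this the case for maps $\Sp^3\to\Sp^2$?}
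\medskip

Some restriction is needed. If $N=\Sp^n$, then $e_M(d)=n^{n/2}\abs{d}\abs{\Sp^n}$ in degree $d$, and a minimizer must be weakly conformal. By Liouville's theorem none exists for $d\ne0$, unless $M$ is conformal to $\Sp^n$ and $\abs d=1$. The results below show that targets of lower dimension behave quite differently. We write $W_g$ for the Weyl tensor, and $\alpha+\gamma$ for the class obtained from $\alpha$ by attaching a sphere of class $\gamma\in\pi_n(N)$.

\begin{theorem}\label{thm:1}
Let $n\ge5$ and $\dim N<n$. Assume one of the following:
\begin{enumerate}
\item[(a)] $(M,g)$ is not locally conformally flat, and the isometry group of $N$ is transitive;
\item[(b)] $W_g$ vanishes nowhere, and $N$ is a sphere with an arbitrary metric.
\end{enumerate}
Then every class $\alpha\in[M,N]$ contains a minimizer. Moreover, every minimizing sequence for \eqref{eq:inf} has a subsequence which converges strongly in $W^{1,n}$.
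\end{theorem}

\begin{theorem}\label{thm:2}
For every $d\in\Z$, the energy $\int_{\Sp^3}\abs{\rd u}^3$ attains its infimum among maps $\Sp^3\to\Sp^2$ of Hopf invariant $d$. Moreover,
\begin{equation}\label{eq:strictsub}
e_{\Sp^3}(d_1+d_2)<e_{\Sp^3}(d_1)+e_{\Sp^3}(d_2)\qquad\text{for all }d_1,d_2\ne0,
\end{equation}
and for $d\neq0$ every minimizing sequence has, after composition with M\"obius transformations, a strongly convergent subsequence.
\end{theorem}

\begin{theorem}\label{thm:3}
Let $n=3$ and $N=\Sp^2$. If $\alpha\in[M,\Sp^2]$ contains no minimizer, then there is $d\ne0$ such that $\alpha=[{\rm const}]+d$ and $e_M(\alpha)=e_{\Sp^3}(d)$. In particular, $\alpha$ contains a minimizer whenever $\alpha^*\colon H^2(\Sp^2;\Z)\to H^2(M;\Z)$ is nonzero.
\end{theorem}

Theorem~\ref{thm:1}(a) covers round spheres, complex projective spaces and compact simply connected Lie groups of dimension less than $n$. The example $N=\Sp^n$ shows that the bound on $\dim N$ cannot be dropped. We do not settle the case $n=4$, locally conformally flat domains of dimension $n\ge5$, or the exceptional classes in Theorem~\ref{thm:3} when $M\neq\Sp^3$.

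For surfaces the problem is classical. Sacks and Uhlenbeck \cite{SaU81} found minimizers in all classes when $\pi_2(N)=0$, and in a generating set of $\pi_2(N)$ in general. Eells and Wood \cite{EW76} showed that maps of degree one from a torus to $\Sp^2$ are never harmonic. Brezis and Coron \cite{BC83} and Jost \cite{Jost84} discovered that a sphere can be attached to a nonconstant map from a surface to $\Sp^2$ for less than its own energy, if the two differentials are aligned. For $n\ge3$, Duzaar and Kuwert \cite{DK98} decomposed minimizing sequences into a minimizer on $M$ and finitely many minimizing spheres. This again gives existence when $\pi_n(N)=0$ and in a generating set of $\pi_n(N)$; see also \cite{KNT99}, and \cite{MS23} for fractional energies.

Rivi\`ere \cite{Riv98} proved that $e_{\Sp^3}(d)$ grows like $\abs{d}^{3/4}$ and deduced that infinitely many Hopf invariants admit a minimizer. The argument does not say which ones. For $d=\pm1$, the sharp curl--Sobolev inequality of Wang and Zhang \cite{WZa} shows that the Hopf fibration is a minimizer. To our knowledge, existence for all $d$ has remained open. In physics this energy is known as the Nicole model \cite{Nic78}, and its solitons of small Hopf charge were computed numerically in \cite{GS10}.

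The idea behind our proofs comes from the work of Wang and Zhang \cite{WZb} on the curl--Yamabe problem. In Aubin's argument \cite{Aub76} the bubble is radial and sees the Weyl tensor only quadratically. Wang and Zhang observed that their bubbles, which are not radial, produce a term that is \emph{linear} in the Weyl tensor, and that trace-freeness lets one orient the bubble so that this term is negative. A linear Weyl term also occurs in the blow-up analysis of sign-changing solutions by Premoselli and Robert \cite{PR24}.

The computation in \cite{WZb} uses explicit extremals, whereas minimizing $n$-harmonic spheres are almost never known. We replace it by a Fourier argument: the linear term can vanish in all M\"obius positions only if the stress-energy tensor of the bubble is zero. In dimension three there is no Weyl tensor. There we orient the bubble against the differential of the other map, as in \cite{BC83,Jost84}. For surfaces the resulting interaction is bilinear. For $n=3$ it is not, and its sign comes from an explicit inequality (Lemma~\ref{lem:neck}).

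\smallskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects facts on homotopy classes of Sobolev maps and on the stress-energy tensor. Section~\ref{sec:cc} reduces existence to a strict inequality. It is a self-contained version of the decomposition in \cite{DK98}, and no novelty is claimed for it. The strict inequality is established for $n\ge5$ in Section~\ref{sec:weyl} and for $n=3$ in Section~\ref{sec:three}. Appendix~\ref{app} treats regularity.

\section{Preliminaries}\label{sec:prelim}

We embed $N$ isometrically in some $\R^K$ and let $\Pi$ be the nearest point projection, defined on a tubular neighbourhood of $N$. We identify $\Sp^n$ conformally with $\R^n\cup\{\infty\}$ and abbreviate $e\coloneqq e_{\Sp^n}$. M\"obius transformations and coordinate charts on $M$ are always orientation preserving. Composition with a M\"obius transformation changes neither the energy nor the class of a map on $\Sp^n$.

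\subsection{Homotopy classes of Sobolev maps}

For $u\in W^{1,n}(M,N)$ let $u^r(x)\coloneqq\fint_{B_r(x)}u$. Poincar\'e's inequality gives
\[
{\rm dist}(u^r(x),N)^n\le C\int_{B_r(x)}\abs{\rd u}^n,\qquad r\le r_0,
\]
where $r_0$ is a fixed radius below the injectivity radius. We call $u$ \emph{$r$-small} if $\int_{B_r(x)}\abs{\rd u}^n\le\epsilon_0$ for all $x\in M$. Here $\epsilon_0=\epsilon_0(M,N)>0$ is fixed so that, for $r$-small $u$ and $0<s\le r\le r_0$, the map $u^s$ takes values in the tubular neighbourhood of half the width.

Every $u$ is $r$-small for some $r$, and $[u]$ is by definition the class of the continuous maps $\Pi\circ u^s$, $0<s\le r$. For continuous $u$ this is the usual class. Since $\norm{u^r-v^r}_{L^\infty}\le Cr^{-n}\norm{u-v}_{L^1}$, we obtain the following.

\begin{lemma}\label{lem:close}
For each $r\le r_0$ there is $\delta(r)>0$ such that $[u]=[v]$ whenever $u$ and $v$ are $r$-small and $\norm{u-v}_{L^1}\le\delta(r)$.
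\end{lemma}

Thus $[u]$ is locally constant on $W^{1,n}(M,N)$. Smooth maps are dense in this space \cite{ScU83,BN95}, so \eqref{eq:inf} may be computed with smooth maps. A map of very small energy is $r_0$-small and, by Poincar\'e's inequality, $L^1$-close to a constant map. Hence there is $\epsilon_1>0$ with
\begin{equation}\label{eq:gap}
e(\gamma)\ge\epsilon_1\qquad\text{for all }\gamma\in\pi_n(N)\setminus\{0\}.
\end{equation}

\subsection{Attaching spheres}

Because $M$ is connected and oriented and $N$ is simply connected, pinching off a coordinate ball defines an action $(\alpha,\gamma)\mapsto\alpha+\gamma$ of $\pi_n(N)$ on $[M,N]$. For $M=\Sp^n$ it is the group law. If two continuous maps $u,v$ agree outside a coordinate ball $B_\rho$, then
\begin{equation}\label{eq:diff}
[v]=[u]+[\varpi],\qquad\varpi(y)\coloneqq\begin{cases}v(y),&\abs y\le\rho,\\ u(\rho^2y/\abs{y}^2),&\abs y\ge\rho.\end{cases}
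\end{equation}
The energy of $\varpi$ is the sum of the Euclidean energies of $u$ and $v$ on $B_\rho$.

We shall use the following case of \eqref{eq:diff}. Let $\omega\colon\Sp^n\to N$ be continuous and put $\omega_\epsilon(y)\coloneqq\omega(y/\epsilon)$. Suppose that $v=u$ outside $B_\rho$ and $v=\omega_\epsilon$ in $B_{\rho'}$, where $\rho'<\rho$. If the images of $u$ on $\{\abs y\le\rho\}$, of $v$ on $\{\rho'\le\abs y\le\rho\}$ and of $\omega_\epsilon$ on $\{\abs y\ge\rho'\}$ lie in one small geodesic ball of $N$, then
\begin{equation}\label{eq:glue}
[v]=[u]+[\omega].
\end{equation}

\begin{lemma}\label{lem:sub}
For all $\alpha\in[M,N]$ and $\gamma\in\pi_n(N)$ we have $e_M(\alpha+\gamma)\le e_M(\alpha)+e(\gamma)$.
\end{lemma}
\begin{proof}
Take smooth $u\in\alpha$ and $\omega\in\gamma$. At an arbitrarily small cost in energy, we may assume that $u\equiv q_1$ on a small ball $B_\rho$ in normal coordinates, and that $\omega\equiv q_0$ on $\{\abs y\ge R\}$. Let $\sigma\colon[0,1]\to N$ be a smooth path from $q_0$ to $q_1$. Define $v=u$ outside $B_\rho$,
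\[
v(y)=\sigma\big(1+L^{-1}\log(\abs y/\rho)\big)\quad\text{for }\rho e^{-L}\le\abs y\le\rho,
\]
and $v(y)=\omega(Re^Ly/\rho)$ for $\abs y\le\rho e^{-L}$. By \eqref{eq:diff}, $[v]=\alpha+\gamma$. Moreover,
\[
E(v)\le E(u)+(1+C\rho^2)\big(E(\omega)+CL^{1-n}\big).
\]
Let $L\to\infty$ and $\rho\to0$.
\end{proof}

\subsection{The stress-energy tensor}

For $\omega\in C^1(\R^n,N)$ set
\[
T^\omega_{ij}\coloneqq\abs{\rd\omega}^{n-2}\langle\partial_i\omega,\partial_j\omega\rangle-\frac1n\abs{\rd\omega}^n\delta_{ij}.
\]
This tensor is symmetric and trace-free. For small symmetric matrices $h$,
\begin{equation}\label{eq:var}
\abs{\rd\omega}_{\delta+h}^n\sqrt{\det(\delta+h)}=\abs{\rd\omega}^n-\frac n2\langle T^\omega,h\rangle+O(\abs h^2\abs{\rd\omega}^n).
\end{equation}
If $\varphi$ is conformal, with $\rd\varphi=\lambda O$ for $\lambda>0$ and $O$ orthogonal, then
\begin{equation}\label{eq:Tconf}
T^{\omega\circ\varphi}=\lambda^n\,O^t\,(T^\omega\circ\varphi)\,O.
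\end{equation}

\begin{lemma}\label{lem:T}
Let $\omega\colon\Sp^n\to N$ be a minimizer. Then
\begin{equation}\label{eq:decay}
\abs{\omega(y)-\omega(\infty)}\le C(1+\abs y)^{-1},\qquad\abs{\rd\omega(y)}\le C(1+\abs y)^{-2},
\end{equation}
and $\partial_jT^\omega_{ij}=0$ in the sense of distributions. If $\omega$ is not constant and $\dim N<n$, then $T^\omega\not\equiv0$.
\end{lemma}
\begin{proof}
The bounds \eqref{eq:decay} hold because $\omega\in C^1(\Sp^n,N)$ by Proposition~\ref{prop:reg}. Let $\varphi_t$ be the flow of $X\in C_c^\infty(\R^n,\R^n)$. The energy of $\omega\circ\varphi_t$ is the energy of $\omega$ for the metric $\varphi_{-t}^*\delta$, and it is minimal at $t=0$. So \eqref{eq:var} gives $\int T^\omega_{ij}\partial_jX_i=0$.

Finally, let $\dim N<n$ and $\rd\omega(y)\ne0$. A unit vector $\nu\in\ker\rd\omega(y)$ satisfies $T^\omega(\nu,\nu)=-\frac1n\abs{\rd\omega(y)}^n\neq0$.
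\end{proof}

\section{Concentration--compactness}\label{sec:cc}

\begin{lemma}\label{lem:split}
Let $u_k\in W^{1,n}(M,N)$ have bounded energy. Along a subsequence, $u_k\rightharpoonup u$ in $W^{1,n}$ and $\abs{\rd u_k}^n\rdV_g\overset{*}{\rightharpoonup}\mu$. Furthermore, there are distinct points $x_1,\dots,x_l\in M$, $l\ge0$, and classes $\gamma_{j,k}\in\pi_n(N)$ such that, for large $k$,
\[
[u_k]=[u]+\sum_{j=1}^l\gamma_{j,k},\qquad\limsup_{k\to\infty}e(\gamma_{j,k})\le\mu(\{x_j\}).
\]
\end{lemma}
\begin{proof}
By density we may assume that the $u_k$ are smooth. Pass to a subsequence for which $u$ and $\mu$ exist. Let $x_1,\dots,x_l$ be the atoms of $\mu$ of mass at least $\epsilon_0/2$, and let $\mu'$ be $\mu$ with these atoms removed. By lower semicontinuity,
\begin{equation}\label{eq:lsc}
\abs{\rd u}^n\rdV_g\le\mu'.
\end{equation}
Since $M$ is compact, there is $r\le r_0$ such that $\mu'(\overline B_{2r}(x))<\epsilon_0/2$ for all $x$. In particular, $u$ is $r$-small.

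Fix a small $\eta>0$. Choose $\rho\le\eta$ so small that the balls $\overline B_{2\rho}(x_j)$ are disjoint and $\mu'(\overline B_{2\rho}(x_j))\le\eta$. For large $k$, Fubini's theorem gives radii $\rho_{j,k}\in(\rho,2\rho)$ such that, in normal coordinates at $x_j$, the map $f(\theta)\coloneqq u_k(\rho_{j,k}\theta)$ satisfies $\int_{\Sp^{n-1}}\abs{\rd f}^n\le C\eta$. By Morrey's inequality, $\abs{f-q}\le C\eta^{1/n}$ for some $q\in N$. Hence
\[
y\longmapsto\Pi\Big(q+\frac{\abs y}{\rho_{j,k}}\big(f(y/\abs y)-q\big)\Big),\qquad\abs y\le\rho_{j,k},
\]
is a Lipschitz extension of the boundary values of $u_k$, with energy at most $C\eta$. Let $v_k$ be obtained from $u_k$ by making this replacement near every $x_j$. By \eqref{eq:diff},
\[
[u_k]=[v_k]+\sum_j\gamma_{j,k},\qquad\limsup_{k\to\infty}e(\gamma_{j,k})\le(1+C\eta)\big(\mu(\{x_j\})+C\eta\big).
\]

Cover $M$ by finitely many balls $B_r(p_i)$. Each $B_r(x)$ lies in some $B_{2r}(p_i)$, and
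\[
\limsup_{k\to\infty}\int_{B_{2r}(p_i)}\abs{\rd v_k}^n\le\mu'(\overline B_{2r}(p_i))+Cl\eta.
\]
So $v_k$ is $r$-small if $\eta$ is small and $k$ is large. Also $\norm{v_k-u}_{L^1}\le Cl\eta^n+o(1)$. As $r$ does not depend on $\eta$, Lemma~\ref{lem:close} gives $[v_k]=[u]$ for small $\eta$ and large $k$. It remains to let $\eta=\eta_k\to0$ slowly.
\end{proof}

A nonconstant map $u$ on $\Sp^n\subset\R^{n+1}$ is called \emph{balanced} if $\int x\abs{\rd u}^n\rdV=0$. Hersch's lemma \cite{Her70,LY82} states that a nonzero finite measure without atoms on $\Sp^n$ can be moved by a M\"obius transformation to one with centre of mass $0$. So every nonconstant map can be balanced. For a balanced sequence, $\mu$ has centre of mass $0$. Then $0=\int\langle x,x_j\rangle\,\rd\mu\ge2\mu(\{x_j\})-\mu(\Sp^n)$, that is,
\begin{equation}\label{eq:half}
\mu(\{x_j\})\le\tfrac12\,\mu(\Sp^n).
\end{equation}

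\begin{lemma}\label{lem:finite}
For every $L>0$ the set $\{\gamma\in\pi_n(N):e(\gamma)\le L\}$ is finite.
\end{lemma}
\begin{proof}
By \eqref{eq:gap} this holds for $L<\epsilon_1$, so it suffices to pass from $2L/3$ to $L$. Suppose that $u_k$ are balanced maps in pairwise distinct classes, with $E(u_k)\le L+1/k$. Apply Lemma~\ref{lem:split}. By \eqref{eq:half}, $e(\gamma_{j,k})\le2L/3$ for large $k$. Then $[u_k]$ takes only finitely many values along the subsequence, a contradiction.
\end{proof}

Now let $u_k$ be a minimizing sequence in $\alpha\in[M,N]$. By Lemma~\ref{lem:finite} we may assume in Lemma~\ref{lem:split} that $\gamma_{j,k}=\gamma_j$ does not depend on $k$. Put $\gamma\coloneqq\sum_j\gamma_j$, so that $\alpha=[u]+\gamma$. From \eqref{eq:lsc} and Lemma~\ref{lem:sub},
\[
e_M(\alpha)=\mu(M)\ge E(u)+\sum_je(\gamma_j)\ge e_M([u])+e(\gamma)\ge e_M(\alpha).
\]
All these inequalities are therefore equalities. So $u$ is a minimizer and
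\begin{equation}\label{eq:identity}
e_M(\alpha)=E(u)+\sum_je(\gamma_j)=E(u)+e(\gamma).
\end{equation}
If $\gamma=0$, then $[u]=\alpha$ and $E(u_k)\to E(u)$, so the convergence is strong. If $M=\Sp^n$ and the sequence is balanced, then \eqref{eq:half} gives in addition
\begin{equation}\label{eq:half2}
e(\gamma_j)\le\tfrac12\,e(\alpha)\qquad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem:summand}
For every $\gamma\in\pi_n(N)\setminus\{0\}$ there is a nonconstant minimizer $\omega\colon\Sp^n\to N$ with
\[
e(\gamma)=E(\omega)+e(\gamma-[\omega]).
\]
\end{lemma}
\begin{proof}
Call $\gamma'\ne0$ a \emph{summand} if $e(\gamma)=e(\gamma')+e(\gamma-\gamma')$. The class $\gamma$ is a summand, and by Lemma~\ref{lem:finite} there is a summand $\gamma'$ with least $e(\gamma')$. Apply \eqref{eq:identity} to a balanced minimizing sequence in $\gamma'$, and call its weak limit $\omega$. For each $j$, Lemma~\ref{lem:sub} gives
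\[
e(\gamma)=e(\gamma_j)+\Big(E(\omega)+\sum_{i\ne j}e(\gamma_i)+e(\gamma-\gamma')\Big)\ge e(\gamma_j)+e(\gamma-\gamma_j)\ge e(\gamma).
\]
If $\gamma_j\ne0$, then $\gamma_j$ is a summand, and $e(\gamma_j)<e(\gamma')$ by \eqref{eq:half2} and \eqref{eq:gap}. This is impossible. Hence all $\gamma_j$ vanish, and $\omega$ is a minimizer in $\gamma'$.
\end{proof}

\begin{proposition}\label{prop:alt}
Every minimizing sequence in $\alpha\in[M,N]$ has a subsequence converging weakly to a minimizer $u$, with $\alpha=[u]+\gamma$ and $e_M(\alpha)=E(u)+e(\gamma)$ for some $\gamma\in\pi_n(N)$. If $\gamma=0$, the convergence is strong. If $\gamma\neq0$, there is a nonconstant minimizer $\omega\colon\Sp^n\to N$ such that
\begin{equation}\label{eq:equality}
e_M([u]+[\omega])=E(u)+E(\omega).
\end{equation}
\end{proposition}
\begin{proof}
Only the last assertion remains to be shown. Take $\omega$ from Lemma~\ref{lem:summand}. By \eqref{eq:identity} and Lemma~\ref{lem:sub},
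\[
E(u)+E(\omega)+e(\gamma-[\omega])=e_M(\alpha)\le e_M([u]+[\omega])+e(\gamma-[\omega]).
\]
This is one inequality in \eqref{eq:equality}, and Lemma~\ref{lem:sub} gives the other.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:weyl}

In this section $n\ge5$. Our task is to exclude \eqref{eq:equality}.

\subsection{The energy expansion}

Let $\mathcal W$ be the space of trace-free algebraic curvature tensors on $\R^n$. For $W\in\mathcal W$ and a minimizer $\omega\colon\Sp^n\to N$, put
\[
h_W(y)_{ij}\coloneqq W_{ikjl}y^ky^l,\qquad c_W(\omega)\coloneqq\int_{\R^n}\langle T^\omega,h_W\rangle\,\rd y.
\]
The integral converges by \eqref{eq:decay}. The entries of $h_W$ are harmonic polynomials, and
\begin{equation}\label{eq:hW}
h_W(y)\,y=0,\qquad R\,h_W(y)\,R^t=h_{R\cdot W}(Ry)\quad\text{for }R\in{\rm O}(n),
\end{equation}
where $R\cdot W$ denotes the natural action.

Fix $x_0\in M$ and an oriented orthonormal frame at $x_0$, and regard $W\coloneqq W_g(x_0)$ as an element of $\mathcal W$. After a conformal change which preserves $g(x_0)$, we may assume that ${\rm Ric}(x_0)=0$, see \cite[Section 5]{LP87}. In normal coordinates we then have
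\begin{equation}\label{eq:metric}
g=\delta-\tfrac13h_W(y)+O(\abs y^3).
\end{equation}

\begin{lemma}\label{lem:exp}
Let $u\in C^1(M,N)$, and let $\omega\colon\Sp^n\to N$ be a minimizer with $\omega(\infty)=u(x_0)$. Then, as $\epsilon\to0$,
\[
e_M([u]+[\omega])\le E(u)+E(\omega)+\frac n6\,c_W(\omega)\,\epsilon^2+O(\epsilon^{5/2}).
\]
\end{lemma}
\begin{proof}
Use normal coordinates on $N$ centred at $u(x_0)$. On the annulus $A\coloneqq\{\sqrt\epsilon\le\abs y\le2\sqrt\epsilon\}$, the bounds \eqref{eq:decay} give
\[
\abs u+\abs{\omega_\epsilon}\le C\sqrt\epsilon,\qquad\abs{\rd u}+\abs{\rd\omega_\epsilon}\le C.
\]
Let $\chi$ be a cut-off function which equals $1$ on $B_{\sqrt\epsilon}$, vanishes outside $B_{2\sqrt\epsilon}$, and satisfies $\abs{\rd\chi}\le2/\sqrt\epsilon$. Define $v=\omega_\epsilon$ in $B_{\sqrt\epsilon}$, $v=\chi\omega_\epsilon+(1-\chi)u$ on $A$, and $v=u$ elsewhere. By \eqref{eq:glue}, $[v]=[u]+[\omega]$.

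The energy of $v$ outside $B_{2\sqrt\epsilon}$ is at most $E(u)$. Since $\abs{\rd v}\le C$ on $A$, the energy on $A$ is $O(\epsilon^{n/2})$. By \eqref{eq:var}, \eqref{eq:metric} and scaling,
\[
\int_{B_{\sqrt\epsilon}}\abs{\rd v}_g^n\,\rdV_g=\int_{\abs y\le\epsilon^{-1/2}}\Big(\abs{\rd\omega}^n+\frac n6\,\epsilon^2\langle T^\omega,h_W\rangle+O(\epsilon^3\abs y^3\abs{\rd\omega}^n)\Big)\rd y.
\]
By \eqref{eq:decay}, the function $\abs y^3\abs{\rd\omega}^n$ is integrable, and the integral of $\abs y^2\abs{\rd\omega}^n$ over $\{\abs y\ge\epsilon^{-1/2}\}$ is $O(\epsilon^{(n-2)/2})$. The right-hand side is therefore at most $E(\omega)+\frac n6c_W(\omega)\epsilon^2+O(\epsilon^3)$. Since $n/2\ge5/2$, the lemma follows.
\end{proof}

\subsection{Positioning the bubble}

We first choose the point of the bubble which is sent to infinity, and then a rotation.

\begin{lemma}\label{lem:pole}
Let $\omega\colon\Sp^n\to N$ be a minimizer with $T^\omega\not\equiv0$. Then there is a M\"obius transformation $\varphi$ such that the linear form $W\mapsto c_W(\omega\circ\varphi)$ on $\mathcal W$ is not zero.
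\end{lemma}
\begin{proof}
Suppose not, and write $T=T^\omega$. Fix a reflection $\sigma$ in a hyperplane through $0$. For $z\in\R^n$ consider the M\"obius transformation
\[
\varphi_z(y)\coloneqq z+\frac{\sigma y}{\abs y^2},\qquad\rd\varphi_z=\abs y^{-2}O,\qquad O=\sigma\Big({\rm id}-2\frac{y\otimes y}{\abs y^2}\Big).
\]
With $y'=\varphi_z(y)$, \eqref{eq:hW} gives
\[
O\,h_W(y)\,O^t=\sigma\,h_W(y)\,\sigma=h_{\sigma\cdot W}(\sigma y)=\frac{h_{\sigma\cdot W}(y'-z)}{\abs{y'-z}^4}.
\]
By \eqref{eq:Tconf} and a change of variables,
\[
0=c_W(\omega\circ\varphi_z)=\int_{\R^n}\frac{\langle T(y'),h_{\sigma\cdot W}(y'-z)\rangle}{\abs{y'-z}^4}\,\rd y'.
\]
As $z$ and $W$ are arbitrary, we conclude that
\begin{equation}\label{eq:conv}
\sum_{i,j}T_{ij}*K_{ij}\equiv0,\qquad K\coloneqq\abs y^{-4}h_W(y),\qquad\text{for every }W\in\mathcal W.
\end{equation}

If $P$ is a homogeneous harmonic polynomial of degree $2$, the Fourier transform of $P(y)\abs y^{-4}$ is a nonzero dimensional constant times $P(\xi)\abs\xi^{-n}$, see \cite[Chapter IV, Theorem 4.1]{SW71}. Also $T\in L^1\cap L^\infty$, so $\widehat T$ is continuous. Let $\psi$ be such that $\widehat\psi\in C_c^\infty(\R^n\setminus\{0\})$. Then $K*\psi$ is a Schwartz function. Convolving \eqref{eq:conv} with $\psi$ and taking Fourier transforms, we find
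\begin{equation}\label{eq:fourier}
\sum_{i,j}\widehat T_{ij}(\xi)\,h_W(\xi)_{ij}=0\qquad\text{for all }\xi\ne0\text{ and }W\in\mathcal W.
\end{equation}

Fix $\xi\neq0$ and put $\nu=\xi/\abs\xi$. Let $S$ be the real or the imaginary part of $\widehat T(\xi)$. It is symmetric and trace-free, and $S\nu=0$ by Lemma~\ref{lem:T}. Define
\[
Q\coloneqq\nu\otimes\nu-\frac{{\rm id}-\nu\otimes\nu}{n-3},\qquad W_{ikjl}\coloneqq S_{ij}Q_{kl}+Q_{ij}S_{kl}-S_{il}Q_{kj}-Q_{il}S_{kj}.
\]
As a Kulkarni--Nomizu product, $W$ is an algebraic curvature tensor. We have ${\rm tr}\,Q=-\frac2{n-3}$ and $SQ=QS=-\frac1{n-3}S$. Hence the Ricci contraction of $W$ is
\[
({\rm tr}\,Q)S+({\rm tr}\,S)Q-SQ-QS=0,
\]
and $W\in\mathcal W$. Moreover $h_W(\nu)=S$, so \eqref{eq:fourier} gives $\abs S^2=0$. Thus $\widehat T\equiv0$, which contradicts $T\not\equiv0$.
\end{proof}

\begin{lemma}\label{lem:rot}
Let $\omega\colon\Sp^n\to N$ be a minimizer for which $W\mapsto c_W(\omega)$ is not zero. Then for every $W\in\mathcal W\setminus\{0\}$ there is $R\in\SO(n)$ with $c_W(\omega\circ R)<0$.
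\end{lemma}
\begin{proof}
By \eqref{eq:Tconf} and \eqref{eq:hW}, $c_W(\omega\circ R)=c_{R\cdot W}(\omega)$. For $n\ge5$, $\mathcal W$ is a nontrivial irreducible representation of $\SO(n)$, see \cite[Sections 1.G and 1.H]{Bes87}. So the orbit of $W$ spans $\mathcal W$, and the function $R\mapsto c_{R\cdot W}(\omega)$ does not vanish identically. Its Haar mean is zero, because the mean of $R\cdot W$ is an invariant vector. It therefore takes a negative value.
\end{proof}

These three lemmas give the strict inequality that we need.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
By Proposition~\ref{prop:alt}, it suffices to show that \eqref{eq:equality} fails for all minimizers $u\colon M\to N$ and $\omega\colon\Sp^n\to N$ with $\omega$ nonconstant. Both maps are $C^1$. By Lemmas~\ref{lem:T} and~\ref{lem:pole}, after replacing $\omega$ by $\omega\circ\varphi$, the form $W\mapsto c_W(\omega)$ is not zero. We claim that we can arrange
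\[
W_g(x_0)\ne0,\qquad u(x_0)=\omega(\infty)\qquad\text{for some }x_0\in M.
\]

In case (a), take any $x_0$ with $W_g(x_0)\ne0$. The identity component of the isometry group of $N$ is transitive. Compose $\omega$ with an element of it which sends $\omega(\infty)$ to $u(x_0)$. This changes none of $[\omega]$, $E(\omega)$ and $T^\omega$.

In case (b), if $u$ is onto, take $x_0\in u^{-1}(\omega(\infty))$. If $u$ is not onto, it is null-homotopic and hence constant, and we may replace it by the constant $\omega(\infty)$. This proves the claim.

Rotations fix $\infty$. By Lemma~\ref{lem:rot} we may therefore also assume that $c_W(\omega)<0$ for $W=W_g(x_0)$. Lemma~\ref{lem:exp} with small $\epsilon$ now gives $e_M([u]+[\omega])<E(u)+E(\omega)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:2} and~\ref{thm:3}}\label{sec:three}

In this section $n=3$ and $N=\Sp^2$ is round. The neck between the two maps, which was an error term in Lemma~\ref{lem:exp}, now gives the leading term. We show that it can be built with less energy than is removed from the two maps.

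\subsection{A model neck}

For $z\in\mathbb C$ define the linear map
\[
D_z\colon\R^3\to\R^2,\qquad D_zy\coloneqq\big(({\rm Re}\,z)\,y_1,\ ({\rm Im}\,z)\,y_2\big).
\]
Its Hilbert--Schmidt norm is $\abs z$. Let $\Sigma\coloneqq\{z\ne0:0\le\arg z\le\pi/4\}$.

\begin{lemma}\label{lem:svd}
For every nonzero linear map $A\colon\R^3\to\R^2$ there are $O\in\SO(2)$, $R\in\SO(3)$ and $z\in\Sigma$ with $OAR=D_z$.
\end{lemma}
\begin{proof}
The singular value decomposition gives this with $O\in{\rm O}(2)$ and $R\in{\rm O}(3)$. Reversing the second coordinate in both spaces preserves $D_z$, so we can make $\det O=1$. Reversing the third coordinate of $\R^3$ also preserves $D_z$, so we can then make $\det R=1$.
\end{proof}

The last step uses the kernel of $A$, and it has no analogue for maps into $\Sp^3$.

For a smooth path $z\colon[0,L]\to\mathbb C$, the map $(t,\theta)\mapsto D_{z(t)}\theta$ on the cylinder $[0,L]\times\Sp^2$ has $3$-energy $4\pi\mathcal L(z)$, where
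\[
\mathcal L(z)\coloneqq\int_0^L\fint_{\Sp^2}\Big(\abs{D_{\dot z}\theta}^2+\abs z^2-\abs{D_z\theta}^2\Big)^{3/2}\,\rd\theta\,\rd t.
\]

\begin{lemma}\label{lem:neck}
For all $\zeta_0,\zeta_1\in\Sigma$ there are $a_0,a_1,L>0$ and a smooth path $z\colon[0,L]\to\mathbb C$ from $a_0\zeta_0$ to $a_1\zeta_1$ such that
\begin{equation}\label{eq:neck}
3\,\mathcal L(z)<\abs{z(0)}^3+\abs{z(L)}^3.
\end{equation}
\end{lemma}
\begin{proof}
If $\arg\zeta_0=\arg\zeta_1$, take a constant path and a small $L$. Otherwise, since $\mathcal L$ is invariant under time reversal, we may assume that $\arg\zeta_0<\arg\zeta_1$.

Put $\beta\coloneqq3\pi/8$. Let $Z$ be the curve in $\Sigma$ whose cube is the chord from $1$ to $e^{2i\beta}$, namely
\[
Z^3=e^{i\beta}\cos\beta\,(1+i\tan s),\qquad\phi\coloneqq\arg Z=\frac{\beta+s}3,\qquad-\beta\le s\le\beta.
\]
Its endpoints are $1$ and $e^{i\pi/4}$. Reparametrize it by a time $t$ for which $\abs{\dot Z}=\abs Z$. Then
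\begin{equation}\label{eq:length}
3\abs Z^3\,\rd t=\abs{\rd(Z^3)}=\frac{\cos\beta}{\cos^2s}\,\rd s.
\end{equation}
Let $\psi\coloneqq\arg\dot Z$. Since $Z^2\dot Z$ is a positive multiple of $ie^{i\beta}$, we have $\psi+2\phi=\frac\pi2+\beta$, that is, $\psi-\phi=\frac\pi2-s$. Consequently
\[
\abs{D_{\dot Z}\theta}^2+\abs Z^2-\abs{D_Z\theta}^2=\abs Z^2\,Y,\qquad Y\coloneqq1+\kappa\,(\theta_1^2-\theta_2^2)\ge0,
\]
where
\[
\kappa=\cos^2\psi-\cos^2\phi=-\sin(\psi+\phi)\sin(\psi-\phi),\qquad\abs\kappa\le\cos s.
\]
On $\Sp^2$ we have $\fint\theta_1^4=\frac15$ and $\fint\theta_1^2\theta_2^2=\frac1{15}$. Hence $\fint Y=1$ and $\fint Y^2=1+\frac4{15}\kappa^2$. The inequalities of Jensen and Cauchy--Schwarz give
\begin{equation}\label{eq:Y}
1\le\fint_{\Sp^2}Y^{3/2}\le\Big(1+\frac4{15}\kappa^2\Big)^{1/2}\le1+\frac2{15}\cos^2s.
\end{equation}
From \eqref{eq:length} and \eqref{eq:Y},
\begin{equation}\label{eq:two}
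3\,\mathcal L(Z)\le\cos\beta\int_{-\beta}^{\beta}\Big(\frac1{\cos^2s}+\frac2{15}\Big)\rd s=2\cos\frac\pi8+\frac\pi{10}\sin\frac\pi8<2.
\end{equation}
The last inequality is equivalent to $\frac\pi{20}<\tan\frac\pi{16}$, which holds because $\tan x>x$.

Let $z$ be the subarc of $Z$ between the rays through $\zeta_0$ and $\zeta_1$. By \eqref{eq:length} and the lower bound in \eqref{eq:Y}, the value of $3\mathcal L$ on any subarc is at least the variation of $\abs Z^3$ along it. The two remaining subarcs therefore contribute at least $1-\abs{z(0)}^3$ and $1-\abs{z(L)}^3$ to $3\mathcal L(Z)$. Subtracting these from \eqref{eq:two} gives \eqref{eq:neck}.
\end{proof}

\subsection{The strict inequality}

\begin{proposition}\label{prop:three}
If $u\in C^1(M^3,\Sp^2)$ and $\omega\in C^1(\Sp^3,\Sp^2)$ are both nonconstant, then
\[
e_M([u]+[\omega])<E(u)+E(\omega).
\]
\end{proposition}
\begin{proof}
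Choose $x_0$ with $\rd u(x_0)\ne0$. By Lemma~\ref{lem:svd} there are oriented normal coordinates at $x_0$ and at $q\coloneqq u(x_0)$ in which $\rd u(x_0)=D_{\zeta_1}$ with $\zeta_1\in\Sigma$.

Composing $\omega$ with rotations of $\Sp^3$ and $\Sp^2$ preserves its energy and class. We may thus assume that $\omega(\infty)=q$ and that the $C^1$ map $\omega^*(y)\coloneqq\omega(y/\abs y^2)$ has $\rd\omega^*(0)\ne0$. Rotations of $\R^3$ commute with the inversion, and rotations of $\Sp^2$ fixing $q$ act as $\SO(2)$ in the normal coordinates. By Lemma~\ref{lem:svd} we may therefore also assume that $\rd\omega^*(0)=D_{\zeta_0}$ with $\zeta_0\in\Sigma$.

Let $a_0,a_1,L$ and $z$ be given by Lemma~\ref{lem:neck}. For small $\delta>0$ put
\[
\rho\coloneqq a_1\delta,\qquad\rho'\coloneqq e^{-L}\rho,\qquad\epsilon\coloneqq a_0\delta\rho'=O(\delta^2).
\]
For $\theta\in\Sp^2$ we have
\[
\omega_\epsilon(\rho'\theta)=\omega^*(a_0\delta\theta)=\delta\big(D_{z(0)}\theta+f_0(\theta)\big),\qquad u(\rho\theta)=\delta\big(D_{z(L)}\theta+f_1(\theta)\big),
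\]
where $f_0,f_1\to0$ in $C^1(\Sp^2)$ as $\delta\to0$. Define a Lipschitz map $v$ by $v=u$ outside $B_\rho$, $v=\omega_\epsilon$ in $B_{\rho'}$, and
\[
v(\rho'e^t\theta)\coloneqq\delta\Big(D_{z(t)}\theta+\Big(1-\frac tL\Big)f_0(\theta)+\frac tLf_1(\theta)\Big),\qquad0\le t\le L.
\]
By \eqref{eq:glue}, $[v]=[u]+[\omega]$. We compute the energy of the three pieces.

Since $\abs{\rd u}=\abs{\zeta_1}+o(1)$ on $B_\rho$,
\[
\int_{M\setminus B_\rho}\abs{\rd v}_g^3\,\rdV_g=E(u)-\frac{4\pi}3\abs{z(L)}^3\delta^3+o(\delta^3).
\]
On the annulus, the metrics of domain and target are Euclidean up to a factor $1+o(1)$. By conformal invariance,
\[
\int_{B_\rho\setminus B_{\rho'}}\abs{\rd v}_g^3\,\rdV_g=4\pi\mathcal L(z)\,\delta^3+o(\delta^3).
\]
The Euclidean energy of $\omega_\epsilon$ on $B_{\rho'}$ is $E(\omega)$ minus the energy of $\omega^*$ on $B_{a_0\delta}$. Passing from the Euclidean metric to $g$ changes it by at most $C\epsilon^2\int_{\R^3}\abs y^2\abs{\rd\omega}^3\,\rd y$. This is $O(\delta^4)$, because $\abs{\rd\omega}\le C(1+\abs y)^{-2}$. Hence
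\[
\int_{B_{\rho'}}\abs{\rd v}_g^3\,\rdV_g=E(\omega)-\frac{4\pi}3\abs{z(0)}^3\delta^3+o(\delta^3).
\]
Adding the three identities, we obtain
\[
E(v)=E(u)+E(\omega)+\frac{4\pi}3\Big(3\mathcal L(z)-\abs{z(0)}^3-\abs{z(L)}^3\Big)\delta^3+o(\delta^3).
\]
The coefficient of $\delta^3$ is negative by \eqref{eq:neck}.
\end{proof}

Both theorems now follow from Section~\ref{sec:cc}. We identify $\pi_3(\Sp^2)$ with $\Z$ by the Hopf invariant.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
For $d=0$ the constants are minimizers. Let $d\ne0$. Lemma~\ref{lem:summand} gives a nonconstant minimizer $\omega_1$ with $e(d)=E(\omega_1)+e(d')$, where $d'\coloneqq d-[\omega_1]$. Suppose that $d'\ne0$. The same lemma gives a nonconstant minimizer $\omega_2$ with $e(d')=E(\omega_2)+e(d'')$, where $d''\coloneqq d'-[\omega_2]$. By Propositions~\ref{prop:reg} and~\ref{prop:three} and Lemma~\ref{lem:sub},
\[
e(d)=E(\omega_1)+E(\omega_2)+e(d'')>e([\omega_1]+[\omega_2])+e(d'')\ge e(d),
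\]
which is absurd. So $d'=0$, and $\omega_1$ is a minimizer of Hopf invariant $d$.

Every class now contains a $C^1$ minimizer, so \eqref{eq:strictsub} follows from Proposition~\ref{prop:three}.

Finally, take a minimizing sequence for $d\ne0$ and balance it. By \eqref{eq:identity} and \eqref{eq:strictsub}, exactly one of the classes $[u],\gamma_1,\dots,\gamma_l$ is nonzero. By \eqref{eq:half2} it is not one of the $\gamma_j$. Hence $\gamma=0$, and a subsequence converges strongly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Suppose that $\alpha$ contains no minimizer. Then $\gamma\ne0$ in Proposition~\ref{prop:alt}, so \eqref{eq:equality} holds. By Propositions~\ref{prop:reg} and~\ref{prop:three}, $u$ must be constant. Thus $\alpha=[{\rm const}]+\gamma$ and $e_M(\alpha)=e(\gamma)$. Such a class factors through $\Sp^3$ and therefore induces the zero map on $H^2$.
\end{proof}

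\appendix
\section{Regularity of minimizers}\label{app}

\begin{proposition}\label{prop:reg}
Every minimizer $u\in W^{1,n}(M,N)$ belongs to $C^{1,\tau}(M,N)$ for some $\tau>0$.
\end{proposition}
\begin{proof}
Choose $r\le r_0$ such that $\int_{B_r(x)}\abs{\rd u}^n\le\epsilon_0/2$ for all $x$. Then choose $\rho\le r$ so small that ${\rm diam}(N)\,{\rm Vol}(B_\rho(x))\le\delta(r)$ for all $x$.

Suppose that $v\in W^{1,n}(M,N)$ agrees with $u$ outside some $B_\rho(x)$ and has smaller energy. Then $v$ is $r$-small and $\norm{u-v}_{L^1}\le\delta(r)$. Lemma~\ref{lem:close} gives $[v]=[u]$, which contradicts the minimality of $u$. So on each ball of radius $\rho$, the map $u$ minimizes the $n$-energy among all maps with the same boundary values.

By the regularity theory of Hardt--Lin \cite{HL87} and Luckhaus \cite{Luc88}, a local minimizer of the $p$-energy with values in a closed manifold is locally $C^{1,\tau}$ outside a closed set of vanishing $(n-p)$-dimensional Hausdorff measure. For $p=n$ this set is empty.
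\end{proof}

\end{document}
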